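\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\bT}{\mathbb T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\med}{med}

\title{Brinkman's law in arbitrarily perforated domains holds in dimensions two and three and fails in higher dimensions}
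\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the no-slip Stokes system in an arbitrary sequence of open subsets of a bounded set of $\R^d$. For $d=2,3$ we prove that every homogenized limit is a Brinkman law, whose friction is a uniformly bounded and positive matrix times the strange term of the Laplace operator in the same domains. For $d=2$ the matrix is always twice the identity. For every $d\ge4$ we construct domains whose limit is nonlocal. The positive results follow from an approximation theorem for nearly solenoidal fields, which also shows that the incompressible limit of the Lam\'e system is uniform over all open subsets of a bounded set in dimensions two and three.

\smallskip
\noindent{\bf Mathematics subject classification (MSC 2020)}: 35B27, 76D07, 76S05, 31B15
\end{abstract}

\maketitle

\section{Introduction}

This article asks which effective laws can arise when a viscous incompressible fluid flows past obstacles of arbitrary size, shape and position. Let $D\subset\R^d$ be open and bounded, and consider
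\begin{equation}\label{eq:stokes}
-\Delta u_n+\nabla p_n=f,\quad \dv u_n=0\quad\text{in }\Omega_n,\qquad u_n=0\quad\text{on }\partial\Omega_n .
\end{equation}
The \emph{torsion function} of a bounded open set $\Omega$ is the solution in $H^1_0(\Omega)$ of $-\Delta w=1$. Our assumptions are:
\begin{enumerate}
\item[(P1)] The sets $\Omega_n\subset D$ are open, and their torsion functions $w_n$ converge weakly in $H^1_0(D)$.
\item[(P2)] The force $f$ belongs to $H^{-1}(D)$.
\end{enumerate}
Every sequence of open subsets of $D$ has a subsequence satisfying (P1).

For the Laplace operator the corresponding question has a complete answer. Cioranescu and Murat \cite{CM} showed that periodic holes of critical size create a zeroth order ``strange term''. Jing \cite{Jing} treated all sizes of periodic holes by one argument, in which the capacity of the hole links the different regimes. Dal Maso and Mosco \cite{DMM} proved that for any sequence of domains the limit operator is $-\Delta+\mu$, where $\mu$ is a measure. This was extended to elliptic systems without constraints in \cite{DMT,CG}.

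For the Stokes system the expected limit is Brinkman's law. Allaire \cite{Al} derived it for periodic holes, and within an abstract framework that postulates test functions and a restriction operator. Unified periodic theories in the spirit of \cite{Jing} are given in \cite{Lu,JLP}. Beyond periodicity, there are results for separated holes \cite{FNN,Hil}, for random balls that may overlap \cite{GH}, and recently for slender bodies and thin trusses \cite{HH1,HH2}. The abstract result in \cite{BLMO} takes the existence of solenoidal test functions as a hypothesis. To our knowledge no analogue of the Dal Maso--Mosco theorem was available. The difficulty is that cut-off functions destroy incompressibility, while the divergence has no uniformly bounded right inverse on general domains.

We show that the analogue is true for $d=2,3$ and false for $d\ge4$. It can fail because obstacles may contain pipes, which carry hydraulic power from one place to another. For $d\ge4$ an efficient network of pipes can have small capacity. For $d\le3$ it cannot, and in three dimensions this comes down to the divergence of the harmonic series (Lemma \ref{lem:sphere}).

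The proof has two main new ingredients. The first is a right inverse of the divergence of the form $W\nabla H-H\nabla W$, where $W$ and $H$ solve Schr\"odinger equations with the same potential. We control it by a monotonicity formula for a Gram determinant, using Gaussian averages as in Poon's frequency function \cite{Poon}. The second is a decomposition of an arbitrary pressure into a square integrable part and a step function that can be truncated. There we use the stopping time argument of Lerner \cite{Ler}.

Section \ref{sec:main} states the results. The local divergence problem is solved in section \ref{sec:local}. Section \ref{sec:hom} deduces homogenization from the approximation theorem, which is proved in section \ref{sec:approx}. Section \ref{sec:two} identifies the limit for $d=2$, and section \ref{sec:high} gives the counterexample. Standard inequalities are collected in the Appendix.

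\smallskip
\noindent{\bf Notations.} Functions in $H^1_0$ are extended by zero, and we use the same symbols for scalar and vector valued spaces. We write $\|\cdot\|$ for the $L^2$ norm and set
\[
V(\Omega)=\{u\in H^1_0(\Omega):\dv u=0\},\qquad E_\lambda(u)=\|\nabla u\|^2+\lambda\|\dv u\|^2 .
\]
Concentric dilates of balls and cubes are written $aB$ and $aQ$. The side of a cube is $\ell(Q)$, and $\cM$ is the uncentered maximal operator. For $0<a<b$, the logarithmic cut-off $\theta_{a,b}(t)$ equals $0$ for $t\le a$, $\log(t/a)/\log(b/a)$ on $[a,b]$, and $1$ for $t\ge b$. Constants $c,C$ depend only on $d$, unless other dependence is displayed. By scaling we assume that $D$ lies in the unit ball, so torsion functions are at most $1$. We often use that $v\in H^1_0(\Omega)$ whenever $v\in H^1(\R^d)$ and $|v|$ is bounded by an element of $H^1_0(\Omega)$.

\section{Preliminaries and the main results}\label{sec:main}

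We first recall the scalar theory \cite{DMM,DMG}. Under (P1), let $w$ be the limit of $w_n$. There is a Borel measure $\mu$ on $D$, with values in $[0,\infty]$ and vanishing on sets of zero capacity, with the following properties. The Dirichlet integrals on $H^1_0(\Omega_n)$ $\Gamma$-converge to $\|\nabla v\|^2+\int v^2d\mu$ on $X=H^1_0(D)\cap L^2(\mu)$. Moreover $w\in X$,
\begin{equation}\label{eq:w}
\int\nabla w\cdot\nabla v+\int wv\,d\mu=\int v\qquad\text{for all }v\in X,
\end{equation}
and each $v\in X$ vanishes quasi everywhere on $\{w=0\}$. Here and below, $\Gamma$-convergence is in $L^2(D)$, functionals equal $+\infty$ off their domains, and quasi-continuous representatives are used.

The solution $u_n\in V(\Omega_n)$ of \eqref{eq:stokes} is defined by $\int\nabla u_n:\nabla v=\la f,v\ra$ for all $v\in V(\Omega_n)$. The \emph{Stokes energy} of $\Omega$ is the functional $\|\nabla u\|^2$ with domain $V(\Omega)$.

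\subsection{Homogenization results}

\begin{theorem}\label{thm:hom}
Let $d\in\{2,3\}$ and assume {\upshape(P1)}.
\begin{enumerate}
\item There are a subsequence and a Borel field $A$ of symmetric matrices, with
\begin{equation}\label{eq:A}
I\le A\le CI,\qquad \tr A^{-1}\le d-1,
\end{equation}
such that the Stokes energies of $\Omega_n$ $\Gamma$-converge to $\|\nabla u\|^2+\int Au\cdot u\,d\mu$ on $V(D)\cap X$. In particular, for every $f$ as in {\upshape(P2)}, $u_n$ converges weakly in $H^1_0(D)$ to the unique $u\in V(D)\cap X$ with
\[
\int\nabla u:\nabla v+\int Au\cdot v\,d\mu=\la f,v\ra\qquad\text{for all }v\in V(D)\cap X .
\]
\item If $d=2$, one can take $A=2I$, and the whole sequence converges.
\end{enumerate}
\end{theorem}

\begin{remark}
The limit problem is the weak form of Brinkman's law $-\Delta u+Au\,\mu+\nabla p=f$. The measure may be singular or infinite, so sieves and solid walls are included. If the limit for the Laplace operator is the Dirichlet problem in an open set, the theorem says that the same holds for the Stokes system. For periodic balls in $\R^3$ one has $A=\frac32I$ \cite{Al}, so the trace bound is attained. The Darcy regime corresponds to $w=0$ and $u=0$; we do not study rescaled limits there.
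\end{remark}

A quadratic form $\cF$ on $V(D)$ is called \emph{local} if $\cF(u+v)=\cF(u)+\cF(v)$ whenever $u$ and $v$ have disjoint supports. The energy of a Brinkman law is local, whatever its matrix valued measure.

\begin{theorem}\label{thm:high}
Let $d\ge4$ and let $D$ be the unit ball. There are open sets $\Omega_n\subset\Omega_n'\subset D$, differing only by a flat disc whose radius tends to zero, whose Stokes energies $\Gamma$-converge to continuous quadratic forms $\cF$ and $\cF'$ on $V(D)$ such that $\cF-\cF'$ has rank exactly one. At least one of $\cF$, $\cF'$ is not local.
\end{theorem}

\subsection{Solenoidal approximation and the incompressible limit}

\begin{theorem}\label{thm:approx}
Let $d\in\{2,3\}$. For each $\eps>0$ there is $\delta>0$ such that the following holds for every open set $\Omega\subset D$. If $u\in H^1_0(\Omega)$, $\|\nabla u\|\le1$ and $\|\dv u\|\le\delta$, then there is $v\in V(\Omega)$ with
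\[
\|u-v\|\le\eps,\qquad \|\nabla v\|\le\|\nabla u\|+\eps .
\]
\end{theorem}

\begin{corollary}\label{cor}
Let $d\in\{2,3\}$ and $f\in L^2(D)$.
\begin{enumerate}
\item Let $u^\lambda\in H^1_0(\Omega)$ solve $-\Delta u^\lambda-\lambda\nabla\dv u^\lambda=f$, and let $u$ be the Stokes solution in $\Omega$. Then $\|\nabla(u^\lambda-u)\|\to0$ as $\lambda\to\infty$, uniformly over all open $\Omega\subset D$ and all $\|f\|\le1$.
\item If $\Omega_n\subset\Omega_n'\subset D$ and the torsion functions satisfy $\int(w_n'-w_n)\to0$, then the Stokes solutions satisfy $\|\nabla(u_n'-u_n)\|\to0$.
\end{enumerate}
\end{corollary}

\begin{remark}
The incompressible limit over varying shapes was studied in \cite{HLP} under geometric restrictions. The proof of Theorem \ref{thm:hom}(1) uses $d\le3$ only through Theorem \ref{thm:approx}. Hence Theorem \ref{thm:approx} is false for $d\ge4$.
\end{remark}

\section{Analysis of the local problems}\label{sec:local}

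In this section $d\ge2$ is arbitrary.

\subsection{A bound for Wronskians}
Let $\bT=\R^d/(4\mathbb Z)^d$ and $P_t=e^{t\Delta}$. The point of the next lemma is that no upper bound on the potential enters.

\begin{lemma}\label{lem:wr}
There is $\beta=\beta(d)>0$ with the following property. Let $W\in C^\infty(\bT)$ satisfy $0<W\le1$ and $V:=\Delta W/W\ge-\Lambda$, where $\Lambda\ge0$. Let $L=-\Delta+V$, $g\in C^\infty(\bT)$ and $H_t=e^{-tL}g$. Then
\[
|W\nabla H_t-H_t\nabla W|\le Ct^{-1/2}e^{C\Lambda t}\,W^\beta\,(P_tg^2)^{1/2}.
\]
\end{lemma}

\begin{proof}
Fix $x$ and $t$, and let $z=(W\nabla H_t-H_t\nabla W)(x)$. For $0<s\le t$ write $\la h\ra=P_sh(x)$. This is the expectation of $h(x+\sqrt{2s}\,\zeta)$ for a standard Gaussian vector $\zeta$. Primes denote derivatives in $s$. Define
\[
a^2=\la W^2\ra,\quad m=\la W\ra,\quad y=1-\frac{m^2}{a^2},\quad a^2(y+q)=2s\la|\nabla W|^2+(V+\Lambda)W^2\ra .
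\]
The Gaussian Poincar\'e inequality $\la h^2\ra-\la h\ra^2\le2s\la|\nabla h|^2\ra$ gives $q\ge0$. If $\partial_sh=Lh$, then $\la h^2\ra'=2\la|\nabla h|^2+Vh^2\ra$. This applies to all linear combinations of $W$ and $H_{t-s}$. In particular $s(\log a^2)'=y+q-2\Lambda s$, and since $a\le1$,
\begin{equation}\label{eq:yq}
\int_0^t(y+q)\frac{ds}s\le\log W(x)^{-2}+2\Lambda t .
\end{equation}

\emph{Step 1: Monotonicity.} Let $b^2=\min_{c\in\R}\la(H_{t-s}-cW)^2\ra=\la h^2\ra$, where $\la hW\ra=0$. Then $\la h\ra=\la h(1-mW/a^2)\ra$, so $\la h\ra^2\le yb^2$. By minimality in $c$ and the Poincar\'e inequality,
\[
s(b^2)'=2s\la|\nabla h|^2+Vh^2\ra\ge(1-y-2\Lambda s)b^2 .
\]
The Gram determinant $a^2b^2$ is half the mean square of $W(\xi)H_{t-s}(\xi')-H_{t-s}(\xi)W(\xi')$ over two independent Gaussian points. By Taylor expansion, $a^2b^2/s\to2|z|^2$ as $s\to0$. Since $b^2(t)\le P_tg^2(x)$, we obtain
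\begin{equation}\label{eq:mono}
\frac{2|z|^2}{W(x)^2}\le\frac{P_tg^2(x)}t\exp\Big(2\Lambda t+\int_0^ty\frac{ds}s\Big).
\end{equation}

\emph{Step 2: Control of $y$ by $q$.} As a function of $\zeta$, write $W=m+W_1+R$, where $W_1$ is linear and $R$ contains the Hermite modes of order at least two. Since $a^2q\ge\la|\nabla_\zeta R|^2-R^2\ra$, we have $\la R^2\ra\le a^2q$ and $\la|\nabla_\zeta R|^2\ra\le2a^2q$. Positivity of $W$ gives $(W_1)_-\le|m+R|$, so $\la W_1^2\ra\le2m^2+2\la R^2\ra$. Hence $y\le2(1-y)+3q$, and
\begin{equation}\label{eq:y1}
y=y(1-y)+y^2\le3y(1-y)+3q .
\end{equation}
Next, $m'=\la\Delta W\ra$, and Gaussian integration by parts yields
\[
2smm'=2s\la VW^2\ra-\la\nabla_\zeta R\cdot(\zeta-\nabla_\zeta)(W-m)\ra\le a^2\big(q+C\sqrt{q(y+q)}\big).
\]
Here we used $\la|(\zeta-\nabla_\zeta)h|^2\ra=\la|\nabla_\zeta h|^2\ra+d\la h^2\ra$. Differentiating $1-y=m^2/a^2$ gives
\[
y(1-y)\le sy'+2smm'/a^2+2\Lambda s .
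\]
With \eqref{eq:y1} and Young's inequality, this shows $y\le6sy'+C_0q+12\Lambda s$ for some $C_0=C_0(d)$. We integrate against $ds/s$ and use $0\le y\le1$ and \eqref{eq:yq}:
\[
\int_0^ty\frac{ds}s\le\frac{C_0}{1+C_0}\log W(x)^{-2}+C+C\Lambda t .
\]
Now \eqref{eq:mono} proves the lemma with $\beta=1/(1+C_0)$.
\end{proof}

\subsection{The divergence equation in a thin ball}
Let $B$ be a ball of radius $r$. We call $U\in C(B)\cap H^1_{\rm loc}(B)$ \emph{$\delta$-thin in $B$} if
\[
0\le U\le1,\qquad (1-r^2\Delta)U\ge0\ \text{ in }B,\qquad \inf_{\frac12B}U\le\delta .
\]
In the applications, $U=1$ on the obstacles.

\begin{lemma}\label{lem:div}
For each $t\in(0,\frac12]$ there is $\delta(t)>0$ with the following property. Let $U$ be $\delta(t)$-thin in $B$. Let $g\in L^2$ have integral zero and vanish outside $\frac12B\cap\{U<1-t\}$. Then there is $z\in H^1_0(B\cap\{U<1-t/2\})$ with
\[
\dv z=g,\qquad\|\nabla z\|\le C(t)\|g\|,\qquad\|z\|\le C(t)\|g\|_{H^{-1}(B)} .
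\]
\end{lemma}

\begin{proof}
By scaling, $B$ is the unit ball, viewed as a subset of $\bT$. Let $G=B\cap\{U<1-t/2\}$.

\emph{Step 1: The weight.} Let $\phi\ge0$ and $\phi_0\ge0$ be first Dirichlet eigenfunctions of $G$ and $B$, with the same fixed $L^2$ norm, and let $\lambda$ be the eigenvalue of $\phi$. As $\delta\to0$, \eqref{eq:harnack} gives $U\to0$ in $H^1_{\rm loc}(B)$. Testing with $(1-2U)_+\psi$, $\psi\in C_c^\infty(B)$, shows that $\lambda$ tends to the first eigenvalue of $B$. Hence $\phi\to\phi_0$ in $H^1$, uniformly in $U$. Since $-\Delta\phi\le\lambda\phi$ in $\R^d$, the function $\phi$ is uniformly bounded. We fix the normalization so that $\phi\le\frac12$.

Let $x\in\frac12B$ with $U(x)<1-t$. The function $v=(1-t/2-U-16|\cdot-x|^2)_+$ lies in $H^1_0(G)$, is supported in $\frac34B$, and satisfies $-\Delta v\le C\phi_0$. With the Green operator $\mathcal G$ of $G$, we get
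\[
t/2\le v(x)\le C\mathcal G\phi_0(x)\le C\phi(x)+C\|\phi-\phi_0\|_{L^d}.
\]
So $\phi\ge ct$ on the support of $g$ when $\delta$ is small.

Let $\phi_\eps$ be $\eps$ plus the mollification of $\phi$ at scale $\eps$. It satisfies $-\Delta\phi_\eps\le\lambda\phi_\eps$. Testing this with $\phi_\eps\psi^2$ gives
\begin{equation}\label{eq:mult}
\|\psi\nabla\phi_\eps\|\le C\|\psi\|_{H^1(\bT)},
\end{equation}
and the same bound follows for $\phi$. Fix an integer $k\ge1/\beta$. Lemma \ref{lem:wr} applies to $W=\phi_\eps^k$ with $\Lambda=k\lambda\le C$.

\emph{Step 2: A spectral gap.} We claim that for small $\delta$ and $\eps$,
\begin{equation}\label{eq:gap}
\int|\nabla H|^2+VH^2=\int W^2|\nabla(H/W)|^2\ge c\|H\|^2\qquad\text{if }\int HW=0 .
\end{equation}
Otherwise there is a sequence with $\delta,\eps\to0$ and $\|H\|=1$ along which the left side tends to zero. Since $V\ge-\Lambda$, a subsequence converges to some $H_*$, weakly in $H^1(\bT)$ and strongly in $L^2$. As $\|W\nabla H-H\nabla W\|\to0$, the limit is a multiple of $\phi_0^k$ in $B$. By orthogonality it vanishes there. Outside $(1+\eps)B$ the weight is constant, so $H_*$ is constant on $\bT\setminus\overline B$. Since $H_*\in H^1(\bT)$, it is zero, which is a contradiction.

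\emph{Step 3: The solution.} By \eqref{eq:gap} we can solve $LH=-g/W$ with $\|H\|_{H^1}\le C\|g/W\|_{H^{-1}}$. Set
\[
z_\eps=W\nabla H-H\nabla W=W^2\nabla(H/W).
\]
Then $\dv z_\eps=g$. For small $\eps$ we have $g/W=g\max(\phi_\eps,ct/2)^{-k}$, and the last factor is a multiplier of $H^1$ by \eqref{eq:mult}. Therefore $\|z_\eps\|^2\le\int HLH\le C(t)\|g\|_{H^{-1}}^2$.

For a large constant $\gamma$ write $H=\int_0^\infty e^{-\gamma\tau}e^{-\tau L}g_1\,d\tau$, where $g_1=\gamma H-g/W$ and $\|g_1\|\le C(t)\|g\|$. We have $|e^{-\tau L}g_1|\le e^{\Lambda\tau}P_\tau|g_1|$, and Minkowski's inequality gives $(P_\tau(P_\tau|g_1|)^2)^{1/2}\le CP_{3\tau}|g_1|$. We apply Lemma \ref{lem:wr} at time $\tau/2$ to $e^{-\tau L/2}g_1$, and find
\[
|z_\eps|\le C\phi_\eps\Theta_\eps,\qquad \Theta_\eps=\int_0^\infty e^{-\tau}\tau^{-1/2}P_{3\tau/2}|g_1|\,d\tau=\sqrt\pi\,(1-\tfrac32\Delta)^{-1/2}|g_1| .
\]
Note that $\|\Theta_\eps\|_{H^1}\le C(t)\|g\|$. Since $\operatorname{curl}z_\eps=2k\phi_\eps^{-1}\nabla\phi_\eps\wedge z_\eps$, inequality \eqref{eq:mult} gives
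\[
\|\nabla z_\eps\|\le\|\dv z_\eps\|+C\|\operatorname{curl}z_\eps\|\le\|g\|+C\|\Theta_\eps\nabla\phi_\eps\|\le C(t)\|g\| .
\]
Let $z$ and $\Theta$ be weak $H^1$ limits as $\eps\to0$. Then $|z|\le C\phi\Theta$, and $\phi\Theta\in H^1_0(G)$ by \eqref{eq:mult}. Hence $z\in H^1_0(G)$.
\end{proof}

\section{A unified proof of homogenization}\label{sec:hom}

In this section we take Theorem \ref{thm:approx} for granted. We first record an identity. Let $v_n\in H^1_0(\Omega_n)$ with $v_n\wto v$, and let $\chi$ be smooth. Testing the equation of $w_n$ with $\chi v_n$, and \eqref{eq:w} with $\chi v$, we get
\begin{equation}\label{eq:defect}
\int\chi\,\nabla(v_n-v)\cdot\nabla(w_n-w)\to\int\chi vw\,d\mu .
\end{equation}

\begin{proof}[Proof of part (1) in Theorem \ref{thm:hom}]
\emph{Step 1: The Lam\'e energies.} This step is a known special case of \cite{DMT,CG}; we include a proof. Along a subsequence, the restrictions of $E_\lambda$ to $H^1_0(\Omega_n)$ $\Gamma$-converge for every $\lambda\in\mathbb N$, and the limits are quadratic forms \cite{DM}. They equal $E_\lambda+I_\lambda$, where
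\[
I_\lambda(u)=\min\{\liminf E_\lambda(v_n-u):v_n\in H^1_0(\Omega_n),\ v_n\wto u\}.
\]
The scalar theory gives $\int|u|^2d\mu\le I_\lambda(u)\le(1+\lambda)\int|u|^2d\mu$. The closure of $X$ in $L^2(\mu)$ is $L^2(\{w>0\},\mu)$, because $X$ contains all $\chi w$. So $I_\lambda$ is given by a bounded self-adjoint operator on this space. After complexification, the definition shows that $I_\lambda(e^{i\xi\cdot x}u)=I_\lambda(u)$ for all $\xi$. The operator thus commutes with all bounded multipliers, and hence $I_\lambda(u)=\int A_\lambda u\cdot u\,d\mu$ for a symmetric matrix field $A_\lambda\ge I$. It is nondecreasing in $\lambda$.

\emph{Step 2: $A_\lambda\le CI$ uniformly in $\lambda$.} To construct competitors we may replace $\Omega_n$ by smooth subsets whose torsion functions differ from $w_n$ by $o(1)$ in $H^1$. So we assume that $w_n$ is continuous. Since $\Delta w\ge-1$, the precise representative of $w$ is upper semicontinuous.

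Fix $x_0\in D$ with $s=w(x_0)>0$, and a small dimensional constant $\kappa$. Let $B\subset D$ be a small ball centered at $x_0$. By the mean value inequality, for large $n$ we have $w_n\le(1+2\kappa)s$ on $B$ and $\sup_{\frac12B}w_n\ge(1-\kappa)s$. If the radius satisfies $r^2\le\kappa s$, it follows that $U_n=1-w_n/((1+3\kappa)s)$ is $4\kappa$-thin in $B$.

Take a smooth $h$ with $|h'|\le C$, $h=0$ on $[0,\frac23s]$ and $h(\sigma)=\sigma$ for $\sigma\ge\frac56s$. For $\chi\in C_c^\infty(\frac12B)$ and $|e|=1$, put $u=\chi h(w)e$ and $y_n=\chi h(w_n)e-u$. Then $y_n\wto0$, and by \eqref{eq:defect},
\[
\limsup\|\nabla y_n\|^2\le C\int\chi^2w^2d\mu .
\]
The set $S_n=\frac12B\cap\{w_n>\frac35s\}$ lies in $\{U_n<\frac12\}$, and $|S_n|\ge c|B|$ by \eqref{eq:harnack}. Off $S_n$ we have $\dv y_n=-\dv u$, whose $L^2$ norm there tends to zero. Hence $g_n=(\dv y_n-\fint_{S_n}\dv y_n)\one_{S_n}$ satisfies $\|g_n-\dv y_n\|\to0$, and $g_n\wto0$ in $L^2$.

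Lemma \ref{lem:div} gives $z_n\in H^1_0(\Omega_n)$ with $\dv z_n=g_n$, $\|\nabla z_n\|\le C\|g_n\|$ and $\|z_n\|\to0$. The competitor $u+y_n-z_n$ shows that $I_\lambda(u)\le C\int\chi^2w^2d\mu$. As $\chi$ is arbitrary, $A_\lambda\le CI$ holds $\mu$-a.e.\ on $\frac12B\cap\{w>\frac56s\}$. Countably many such sets cover each set $\{a\le w<1.1a\}$ with $a>0$, so the bound holds on $\{w>0\}$.

\emph{Step 3: The Stokes energies.} Let $A=\lim A_\lambda$ on $\{w>0\}$ and $A=2I$ elsewhere. If $v_n\in V(\Omega_n)$ and $v_n\wto u$, then $\liminf\|\nabla v_n\|^2\ge\|\nabla u\|^2+I_\lambda(u)$ for every $\lambda$. This gives the lower bound. Conversely, for $u\in X$ a diagonal argument gives $v_n\in H^1_0(\Omega_n)$ with
\begin{equation}\label{eq:rec}
v_n\wto u,\qquad\|\dv(v_n-u)\|\to0,\qquad\limsup\|\nabla(v_n-u)\|^2\le\int Au\cdot u\,d\mu .
\end{equation}
If $\dv u=0$, Theorem \ref{thm:approx} turns $v_n$ into a recovery sequence in $V(\Omega_n)$. This proves $\Gamma$-convergence, and convergence of the minimizers $u_n$ follows.

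\emph{Step 4: The trace bound.} We use the electrostatic charge as a trial force, as is done for a single body in \cite{BWGH}. Let $\bP$ be the Leray projection on $\R^d$, $\chi\in C_c^\infty(D)$, $\psi_n=\chi(w_n-w)$ and $\xi_n^i=\bP(\psi_ne_i)$. By Plancherel's identity and \eqref{eq:defect},
\begin{equation}\label{eq:leray}
\sum_i\|\nabla\xi^i_n\|^2=(d-1)\|\nabla\psi_n\|^2\to(d-1)\int\chi^2w^2d\mu .
\end{equation}
For $v_n$ as in \eqref{eq:rec}, the same two facts give $\int\nabla(v_n-u):\nabla\xi_n^i\to\int\chi wu_i\,d\mu$. Therefore
\[
2\int\chi wu_i\,d\mu-\int Au\cdot u\,d\mu\le\liminf\|\nabla\xi_n^i\|^2 .
\]
The supremum of the left side over $u\in X$ is $\int\chi^2w^2(A^{-1})_{ii}\,d\mu$. Summing over $i$ completes the proof of \eqref{eq:A}.
\end{proof}

\section{On the pressure and the incompressible limit}\label{sec:approx}

In this section $d\in\{2,3\}$. Until subsection \ref{sub:end}, $\Omega\subset D$ is a smooth open set and $w$ is its torsion function. No constant depends on $\Omega$. The orthogonal complement of $V(\Omega)$ is the closure of the range of the adjoint of $\dv$. So, in the norm $\|\nabla\cdot\|$,
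\begin{equation}\label{eq:dual}
\dist(u,V(\Omega))=\sup_p\int p\,\dv u,
\end{equation}
where $p$ runs over the functions in $L^2(\Omega)$ for which there is a matrix field $F$ with
\begin{equation}\label{eq:p}
\|F\|\le1,\qquad\int p\,\dv z=\int F:\nabla z\quad\text{for all }z\in H^1_0(\Omega).
\end{equation}
We fix such a $p$, extended by zero. No bound on $\|p\|$ is available.

\subsection{Thin cubes}
Let $J_r=(1-r^2\Delta)^{-1}$ with Dirichlet condition on $\partial\Omega$, and let $U_r=1-J_r1$. This function equals $1$ off $\Omega$, increases with $r$, and satisfies $(1-r^2\Delta)U_r\ge0$ in $\R^d$, with equality in $\Omega$. The kernel of $J_r$ is nonnegative and is dominated by the kernel for the whole space.

For a dyadic cube $Q$ let $B_Q$ be the concentric ball of radius $r=8\ell(Q)$, and set
\[
U_Q=U_r,\qquad\delta_Q=\inf_QU_Q,\qquad A_Q=B_Q\cap\{U_Q<\tfrac34\}.
\]
Fix a small dimensional constant $\delta_0\le\delta(\frac12)$. We call $Q$ \emph{thin} if $\delta_Q\le\delta_0$. A thin cube whose parent is not thin is a \emph{top}. Cubes with $\ell(Q)\ge1$ are not thin, and all small cubes meeting a given compact subset of $\Omega$ are thin. So each thin cube $Q$ and each point $x\in\Omega$ lies in a smallest top, denoted $T(Q)$ or $T(x)$, and all intermediate cubes are thin. Only finitely many tops meet a compact subset of $\Omega$. Carleson families are defined in the Appendix.

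\begin{lemma}\label{lem:tops}
We have $\sum_Q\delta_Q\one_{A_Q}\le C$. Every top $T$ satisfies $U_T\ge\delta_0^4$ on $T$. The tops form a Carleson family, and
\begin{equation}\label{eq:hardytop}
\sum_T|T|\Big(\frac1{\ell(T)}\fint_T|\varphi|\Big)^2\le C\|\nabla\varphi\|^2\qquad\text{for }\varphi\in H^1_0(\Omega).
\end{equation}
\end{lemma}

\begin{proof}
The equations give $U_{2r}-U_r=\frac34J_rU_{2r}\ge\frac34J_rU_r$. At $x\in A_Q$ the kernel of $J_r$ has mass at least $\frac14$, hence mass at least $\frac18$ in $B(x,Cr)$. On that ball $U_r\ge c\delta_Q$ by \eqref{eq:harnack}. Thus $\delta_Q\le C(U_{2r}-U_r)(x)$, and the first claim follows by summing over dyadic $r$.

In $\Omega$ we have $(1-r^2\Delta)U_{2r}^4\le0$, so $U_r\ge U_{2r}^4$. This gives the second claim. Consequently the sets $T\cap A_T$ have bounded overlap. They have measure at least $|T|/2$ by \eqref{eq:harnack}, which proves the Carleson property.

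Finally, $\varphi U_r=\varphi-J_r\varphi+J_r(\varphi-\varphi(x))$ at the point $x$. By kernel domination,
\[
|\varphi|U_r\le|\varphi-J_r\varphi|+Cr\cM(\nabla\varphi).
\]
The spectral theorem gives $\sum_{r\ \rm dyadic}r^{-2}\|\varphi-J_r\varphi\|^2\le C\|\nabla\varphi\|^2$. This and \eqref{eq:carl} yield \eqref{eq:hardytop}.
\end{proof}

\subsection{Decomposition of the pressure}
Let $p_Q$ be a median of $p$ on $Q$, and define the step function $\bar p(x)=p_{T(x)}$ on $\Omega$.

\begin{lemma}\label{lem:dec}
There are functions $\sigma_T\ge0$ with $\sum_T\|\sigma_T\|^2\le C$ such that $|p_Q-p_{T(Q)}|\le\sigma_{T(Q)}$ on each thin cube $Q$. Moreover $\|p-\bar p\|_{L^2(\Omega)}\le C$, and
\begin{equation}\label{eq:jump}
\int|\varphi|\,d|D\bar p|\le C\|\nabla\varphi\|
\end{equation}
for Lipschitz $\varphi$ with compact support in $\Omega$.
\end{lemma}

\begin{proof}
\emph{Step 1: Oscillation on a thin cube.} Let $\Gamma=3Q\cap\{U_Q<\frac14\}$, so that $|3Q\setminus\Gamma|\le C\delta_0|Q|$. Let $|g|\le\one_\Gamma$ with $\int g=0$. Bogovski\u\i's theorem \cite{Ga} gives $z_0\in W^{1,4}_0(3Q)$ with $\dv z_0=g$ and $\|\nabla z_0\|_{L^4}\le C|Q|^{1/4}$. In particular $|z_0|\le C\ell(Q)$. Put $\eta=\min(1,(2-4U_Q)_+)$. Then
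\[
\dv(\eta z_0)=g+z_0\cdot\nabla\eta,\qquad\|\,|z_0|\nabla\eta\|^2\le C\delta_Q|Q|,
\]
by \eqref{eq:harnack}. Lemma \ref{lem:div} gives $z_1\in H^1_0(A_Q)$ with $\dv z_1=z_0\cdot\nabla\eta$. Testing \eqref{eq:p} with $\eta z_0-z_1$, we get $\inf_c\int_\Gamma|p-c|\le C|Q|\omega_Q$, where
\[
\omega_Q=\Big(\fint_{3Q}|F|^{4/3}\Big)^{3/4}+\Big(\frac{\delta_Q}{|Q|}\int_{A_Q}|F|^2\Big)^{1/2}.
\]
By Chebyshev's inequality there is a constant $C_1$ with
\begin{equation}\label{eq:osc}
|\{x\in3Q:|p-p_Q|>C_1\omega_Q\}|\le2^{-d-3}|Q| .
\end{equation}
By Lemma \ref{lem:tops} and \eqref{eq:carl}, we have $\sum\omega_Q^2|Q|\le C$ over any Carleson family of thin cubes.

\emph{Step 2: Stopping time.} We follow \cite{Ler}. For a thin cube $Q$, its \emph{successors} are the maximal dyadic subcubes in which the set in \eqref{eq:osc} has density above $2^{-d-2}$. They cover at most half of $Q$. In a dyadic cube $Q'\subset Q$ that is not strictly contained in a successor, the density is at most $\frac14$, so $|p_{Q'}-p_Q|\le C_1\omega_Q$.

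Let $\cS(T)$ consist of $T$ and, recursively, those successors $Q$ of its members for which $T(Q)=T$. Then
\[
\sigma_T=C_1\sum_{Q\in\cS(T)}\omega_Q\one_Q
\]
has the required pointwise property. The union of the families $\cS(T)$ is Carleson. Indeed, its cubes inside a dyadic cube $Q_0$ belong to tops inside $Q_0$ or to one further top, so their total volume is at most $2|Q_0|+2\sum_{T\subset Q_0}|T|$. Now \eqref{eq:carl} gives $\sum\|\sigma_T\|^2\le C$. Medians converge at Lebesgue points, so $|p-\bar p|(x)\le\sigma_{T(x)}(x)$ almost everywhere.

\emph{Step 3: Jumps.} Consider a point of a dyadic face with different tops $T$ and $T'$ on its two sides, and $\ell(T)\le\ell(T')$. The point lies on $\partial T$. The adjacent cube $Q'$ of side $\ell(T)$ is thin, and $T(Q')=T'$. By \eqref{eq:osc}, $|p_T-p_{Q'}|\le C_1\omega_T$. Therefore
\[
|D\bar p|\le\sum_Tb_T\,\cH^{d-1}|_{\partial T},\qquad b_T=C_1\omega_T+\sum_{Q'}\inf_{Q'}\sigma_{T(Q')},
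\]
where $Q'$ runs over the thin neighbors of $T$ of the same size. These neighbors also form a Carleson family, so $\sum b_T^2|T|\le C$. Now \eqref{eq:jump} follows from the trace inequality $\int_{\partial T}|\varphi|\le C\int_T(|\varphi|/\ell(T)+|\nabla\varphi|)$, together with \eqref{eq:hardytop} and \eqref{eq:carl}.
\end{proof}

\subsection{Truncation of the pressure}
The restriction $d\le3$ is essential in the next lemma.

\begin{lemma}\label{lem:sphere}
Given $s,\kappa,\eps>0$, there are $M$ and $\ell_0>0$ with the following property. If $\ell\le\ell_0$ and $\sup_{B(x,\ell)}w\ge(1+\kappa)s$, then for some $\rho\in[\ell,M\ell]$,
\[
\cH^{d-1}(\partial B(x,\rho)\cap\{w\le s\})\le\eps(\ell/\rho)^{24}\rho^{d-1}.
\]
\end{lemma}

\begin{proof}
Let $r_j=4^j\ell$ and $m_j=\sup_{B(x,r_j)}w\le1$. Given a small $\tau>0$, choose $J$ with $\sum_{j=1}^J\tau/j>1$, and then $\ell_0$ so that $r_{J+1}^2\le\tau/J$. For some $1\le j\le J$ we have $m_{j+1}-m_j\le\tau/j$. Consider
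\[
\psi=\frac1{\kappa s}\Big(m_{j+1}-w+\frac{r_{j+1}^2-|\cdot-x|^2}{2d}\Big),
\]
and rescale $B(x,r_j)$ to the unit ball $B_1$. Then $\psi$ is nonnegative and superharmonic in $B_4$. It is at least $1$ on $Z=\{w\le s\}$, and $\inf_{B_1}\psi\le\alpha:=2\tau/(j\kappa s)$. Let $\nu=-\Delta\psi$. The weak Harnack inequality and the mean value formula give
\[
\nu(B_3)\le C\alpha,\qquad\psi(y)\le C\alpha+C\int_0^1\nu(B(y,t))\,t^{1-d}dt\quad\text{for }y\in B_2 .
\]
Put $L=c_1/\alpha$. Let $Z_1$ be the set of $y\in B_2$ with $\nu(B(y,t))\ge c_2t/L$ for some $t\le1$. By Vitali's lemma, $Z_1$ is covered by balls whose radii sum to at most $Cc_1/c_2$. Off $Z_1$, since $d\le3$,
\[
\int_{e^{-L}}^1\nu(B(y,t))\,t^{1-d}dt\le c_2 .
\]
We take $c_2$ small and then $c_1$ much smaller. Then at least half of the spheres $\partial B_\rho$, $1<\rho<2$, miss $Z_1$. For small $\tau$, the integral over $(0,e^{-L})$ is at least $c$ on $Z\cap B_2\setminus Z_1$. Integration in $y$ shows that this set has volume at most $Ce^{-2L}$. So for some $\rho\in(1,2)$,
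\[
\cH^{d-1}(\partial B_\rho\cap Z)\le C\exp(-c_1j\kappa s/\tau).
\]
If $\tau$ is small, the right side is at most $\eps(2\cdot4^j)^{-24}$ for every $j\ge1$.
\end{proof}

Set $G_u=|\nabla u|+|u||\nabla w|/w$ in $\Omega$. By \eqref{eq:hardy}, $\|G_u\|\le3\|\nabla u\|$.

\begin{lemma}\label{lem:key}
For $s,\eps\in(0,1)$ and $u\in H^1_0(\Omega)$,
\[
\dist(u,V(\Omega))\le C\|G_u\|_{L^2(\{w<2s\})}+\eps\|\nabla u\|+C(s,\eps)\|\dv u\| .
\]
\end{lemma}

\begin{proof}
We may assume $u\in C_c^\infty(\Omega)$. Let $S=\{w>s\}$. We will subtract from $p$ a function that is locally constant on $S$, so that the difference is bounded in $L^2$.

\emph{Step 1: Thin balls centered in $S$.} Let $\gamma=\gamma(s)$ be small, $x\in S$ and $r_1^2\le\gamma s$. The numbers $m(r)=\sup_{B(x,r)}w$ lie in $[s,1]$. Hence there is $r\in[c(s)r_1,r_1]$ with $m(r/2)\ge(1-\gamma)m(r)$. Then $U=1-w/((1+\gamma)m(r))$ is $2\gamma$-thin in $B(x,r)$. Lemma \ref{lem:div} with $t=s/4$, and \eqref{eq:harnack}, give
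\begin{equation}\label{eq:flat}
\inf_c\|p-c\|_{L^2(B(x,r/2)\cap\{w>s/2\})}\le C(s),\qquad|B(x,r/2)\cap\{w\le s/2\}|\le C\gamma r^d .
\end{equation}

In particular there is a small $r_0=r_0(s)$ such that, for each $x\in S$, the first bound holds on $B(x,4r_0)$ with some constant $c_x$. By the mean value inequality, $|B(x,r_0)\cap\{w>s/2\}|\ge c(s)$. So $|c_x-c_{x'}|\le C(s)$ whenever $|x-x'|<2r_0$. The set $\cO=\bigcup_{x\in S}B(x,r_0)$ has at most $C(s)$ components. Two of these balls in the same component are joined by a chain of at most $C(s)$ of them. Hence there is a function $k$, constant on each component of $\cO$, such that
\[
g=(p-k)\one_{\cO\cap\{w>s/2\}}\quad\text{satisfies}\quad\|g\|\le C(s).
\]

\emph{Step 2: The size of $\bar p-k$.} Let $x\in S$ and $T=T(x)$. We use the second bound in \eqref{eq:flat} with $r_1=\min(\ell(T),r_0)$. It gives a dyadic cube $Q$ with $x\in Q\subset T\cap B(x,r_0)$ and $\ell(Q)\ge c(s)\ell(T)$, such that $w>s/2$ on three quarters of $Q$. Then $|p_Q-k(x)|\le4\fint_Q|g|$. By Lemma \ref{lem:dec} and \eqref{eq:carl},
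\begin{equation}\label{eq:aT}
|\bar p(x)-k(x)|\le a_T:=C(s)\fint_T(|g|+\sigma_T),\qquad\sum_Ta_T^2|T|\le C(s).
\end{equation}

\emph{Step 3: Balls around small tops.} Keep $x$ and $T$, and let $r=8\ell(T)$. Let $\psi$ solve $(1-r^2\Delta)\psi=0$ in $B(x,Kr)$ with boundary value $1$. Fix $K=K(d)\ge1$ so that $\psi(x)\le\delta_0^4/2$. With $m=m(Kr)$, the maximum principle in $\Omega\cap B(x,Kr)$ gives
\[
m-w+\frac{K^2r^2-|\cdot-x|^2}{2d}\ge m(U_r-\psi).
\]
We evaluate at $x$ and use Lemma \ref{lem:tops}. This shows $m\ge(1+\delta_0^4/4)s$ if $\ell(T)\le c(s)$.

Let $\eps_1>0$, to be chosen depending on $s$ and $\eps$. Among the finitely many tops $T(x)$, $x\in S$, call \emph{small} those with $\ell(T)\le\ell_1$. By Lemma \ref{lem:sphere}, if $\ell_1=\ell_1(s,\eps_1)$ is small enough, each small top lies in a ball $B^T\Subset\cO$ of radius $\rho_T\le C(s,\eps_1)\ell(T)$ with
\[
\cH^{d-1}(\partial B^T\setminus S)\le\eps_1(\ell(T)/\rho_T)^{24}\rho_T^{d-1}.
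\]
The trace and Poincar\'e inequalities give
\[
\Big(\fint_{\partial B^T}|u|^{4/3}\Big)^{3/4}\le C\fint_T|u|+C\rho_T\Big(\frac{\rho_T}{\ell(T)}\Big)^d\Big(\fint_{B^T}|\nabla u|^{4/3}\Big)^{3/4}.
\]
By H\"older's inequality and $2d\le6$, it follows that
\[
\int_{\partial B^T\setminus S}|u|\le C\eps_1^{1/4}|T|\Big(\frac1{\ell(T)}\fint_T|u|+\inf_T(\cM|\nabla u|^{4/3})^{3/4}\Big).
\]
In view of \eqref{eq:aT}, \eqref{eq:hardytop} and \eqref{eq:carl}, we can fix $\eps_1$ so that
\begin{equation}\label{eq:flux}
\sum_{T\ \rm small}a_T\int_{\partial B^T\setminus S}|u|\le\eps\|\nabla u\| .
\end{equation}

\emph{Step 4: Truncation.} Let $\Phi=\max_{T\,\rm small}a_T\one_{B^T}$, so $\|\Phi\|\le C(s,\eps)$. The other tops $T(x)$, $x\in S$, satisfy $a_T\le M_1=C(s,\eps)$. Define $\Psi:\R\to\R$ by $\Psi(0)=0$, with $\Psi'=0$ within distance $M_1$ of the values of $k$ and $\Psi'=1$ elsewhere. Then $|\Psi(t)-t|\le C(s,\eps)$. Set
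\[
\pi=\Psi(\bar p)+\big[\Psi(k)-\Psi(\med(\bar p,k-\Phi,k+\Phi))\big],
\]
where $\med$ is the middle one of three numbers. The bracket has compact support in $\cO$ and is extended by zero.

We claim that $\pi=\Psi(k)$ on $S$. If $T(x)$ is small, the middle value is $\bar p(x)$ by \eqref{eq:aT}. Otherwise $\Psi$ is constant between $k(x)$ and $\bar p(x)$. The claim follows in both cases, so $D\pi=0$ on $S$. Also,
\[
\|p-\pi\|_{L^2(\Omega)}\le C(s,\eps),\qquad|D\pi|\le2|D\bar p|+\sum_{T\ \rm small}a_T\cH^{d-1}|_{\partial B^T}.
\]
With \eqref{eq:flux}, we conclude that
\[
\int p\dv u=\int(p-\pi)\dv u-\int_{\Omega\setminus S}u\cdot dD\pi\le C(s,\eps)\|\dv u\|+\eps\|\nabla u\|+2\int_{\Omega\setminus S}|u|\,d|D\bar p| .
\]
We bound the last integral by \eqref{eq:jump} with $\varphi=(1-\theta_{s,2s}(w))|u|$, and use \eqref{eq:dual}.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:approx} and Corollary \ref{cor}}\label{sub:end}

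\begin{proof}[Proof of Theorem \ref{thm:approx}]
By density we may take $u\in C_c^\infty(\Omega)$. We may then shrink $\Omega$ to a smooth open set containing its support. Let $\eps<1$, and assume $C(s,\eps)\ge1$ in Lemma \ref{lem:key}. Put $s_1=\eps^2$, and choose $s_{i+1}<s_i/4$ with $\log(s_i/s_{i+1})\ge C(s_i,\eps)/\eps$. These numbers depend only on $\eps$ and $d$.

Each point lies in at most two of the sets $\{s_{i+1}<w<2s_i\}$. So on one of them, with $i\le\lceil\eps^{-2}\rceil$, the $L^2$ norm of $G_u$ is at most $C\eps$. Let $\eta=\theta_{s_{i+1},s_i}(w)$. By \eqref{eq:hardy},
\[
\|\,|u|\nabla\eta\|\le2\eps/C(s_i,\eps),\qquad\|u-\eta u\|\le C\eps .
\]
Also $G_{\eta u}\le2G_u\one_{\{w>s_{i+1}\}}$. Let $\delta$ be the least of the numbers $\eps/C(s_i,\eps)$, $i\le\lceil\eps^{-2}\rceil$. Lemma \ref{lem:key}, applied to $\eta u$ with $s=s_i$, gives $v\in V(\Omega)$ with $\|\nabla(v-\eta u)\|\le C\eps$. This proves the theorem with $C\eps$ in place of $\eps$.
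\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\mathcal J_\lambda(v)=E_\lambda(v)-2\int f\cdot v$. In (1), $\|\nabla u^\lambda\|\le C$ and $\|\dv u^\lambda\|\le C\lambda^{-1/2}$. Theorem \ref{thm:approx} gives $v\in V(\Omega)$ with $\mathcal J_0(v)\le\mathcal J_\lambda(u^\lambda)+o(1)$, uniformly. Hence
\[
E_\lambda(u-u^\lambda)=\mathcal J_0(u)-\mathcal J_\lambda(u^\lambda)\le o(1).
\]

In (2), $\|\nabla(w_n'-w_n)\|^2=\int(w_n'-w_n)\to0$. Choose $L=L_n\to\infty$ with $L^4\|\nabla(w_n'-w_n)\|\to0$, and set
\[
\eta_n=\big(1-\theta_{L,L^2}(|u_n'|)\big)\,\theta_{L^{-2},L^{-1}}(w_n')\,\big(1-L^2(w_n'-w_n)\big)_+ .
\]
Then $|\eta_nu_n'|\le L^4w_n$, so $\eta_nu_n'\in H^1_0(\Omega_n)$. Using \eqref{eq:hardy} for the middle factor, we see that $|u_n'|\nabla\eta_n$ and $(1-\eta_n)u_n'$ tend to zero in $L^2$. Theorem \ref{thm:approx} in $\Omega_n$ now gives $\|\nabla(u_n-u_n')\|^2=\mathcal J_0(u_n)-\mathcal J_0(u_n')\le o(1)$.
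\end{proof}

\section{The two dimensional setting}\label{sec:two}

\begin{proof}[Proof of part (2) in Theorem \ref{thm:hom}]
We know that $\tr A^{-1}\le1$. Since $\tr A\,\tr A^{-1}\ge4$, with equality only for scalar matrices, it suffices to show $\tr A\le4$.

We use $\chi$, $\psi_n$ and $\xi_n^i$ from \eqref{eq:leray}. The planar Stokes fundamental solution gives
\[
r_n:=2\xi_n^i-\psi_ne_i=-\frac1{2\pi}\,\frac{x\,x_i}{|x|^2}*\Delta\psi_n .
\]
The kernel is bounded, and continuous off the origin. The positive measures $\Delta w_n+1$ converge weakly to $\Delta w+1$, which has no atoms because it lies in $H^{-1}_{\rm loc}$. So the measures $\Delta\psi_n$ are bounded, tend weakly to zero, and their variations do not concentrate at any point. It follows that $r_n\to0$ locally uniformly.

Let $u=\chi we_i$, and let $\zeta\in C_c^\infty(\R^2)$ equal $1$ on $D$. The fields
\[
v_n=u+2\zeta\xi_n^i=\chi w_ne_i+\zeta r_n
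\]
converge weakly to $u$, and $E_\lambda(v_n)=E_\lambda(u)+4\|\nabla\xi_n^i\|^2+o(1)$. Moreover $|v_n|\le|\chi|w_n+\eps_n$ with $0<\eps_n\to0$. Put $\theta_n=\theta_{\eps_n,\sqrt{\eps_n}}(|v_n|)$. Then $\theta_nv_n\in H^1_0(\Omega_n)$, $\theta_nv_n\wto u$, and $\nabla(\theta_nv_n)-\theta_n\nabla v_n\to0$ in $L^2$. Hence $E_\lambda(\theta_nv_n)\le E_\lambda(v_n)+o(1)$, and so
\[
I_\lambda(\chi we_i)\le4\liminf\|\nabla\xi_n^i\|^2 .
\]
We sum over $i$, use \eqref{eq:leray} and let $\lambda\to\infty$. This gives $\tr A\le4$. The limit does not depend on the subsequence, so the whole sequence converges.
\end{proof}

\section{The higher dimensional setting}\label{sec:high}

Let $d\ge4$. The obstacles will be hollow balls with a small orifice, connected by two trees of pipes. The orifices face upstream on one tree and downstream on the other. Opening a single valve between the trees then changes the limit.

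We work in units in which the balls have radius one. Four parameters are fixed in this order, independently of $n$: $\eps$ small, $L$ large, $\tau$ small, and $\rho$ small.

\subsection{The construction}
Let $K=4^{d+2}$, $n'=(2d+4)n$ and $J=n+n'$. In the hyperplane $\{x_d=0\}$, a cube of level $k$ is a cube of the grid of side $LK^k$. Select two adjacent cubes $Q^+$ and $Q^-$ of level $J$ touching the origin. In each selected cube of level $k\ge1$, select all $K^{d-1}$ subcubes of level $k-1$ if $k>n'$, and any $K^{d-2}/2$ of them if $k\le n'$. A selected cube of level $k$ then contains $N_k=\gamma_kK^{k(d-2)}$ selected cubes of level $0$, where
\[
\gamma_k=\max(2^{-k},K^{k-J}),\qquad\sum_{k=0}^J\gamma_k\le4 .
\]
Let $x_1,\dots,x_N$, with $N=2K^{J(d-2)}$, be the centers of the selected cubes of level $0$. Put $s_i=\pm1$ for $x_i\in Q^\pm$.

Place a node at height $LK^k$ above the center of each selected cube of level $k$. Join it by segments, called edges of level $k$, to the nodes of its selected subcubes, or to the center $x_i$ if $k=0$. Join the two highest nodes by one more edge of level $J$, the \emph{bridge}. The \emph{tube} of an edge of level $k$ is its neighborhood of radius $R_k=\tau(K/4)^k$.

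Let $\cR$ be the union of the tubes and the balls $B(x_i,1)$. We enlarge it slightly near the junctions, within the tubes of doubled radius, to make it smooth. The two trees meet only through the bridge, and no other tube meets the middle third of the bridge. Let $D_n=B(0,\Lambda)$, where $\Lambda=CLK^J$ is such that $\cR\subset\frac14D_n$. The orifices are $O_i=\partial B(x_i,1)\cap B(x_i+s_ie_1,\rho)$. Define
\[
\Omega_n^0=D_n\setminus\overline\cR,\qquad\Omega_n'=\Omega_n^0\cup\cR\cup\bigcup_iO_i .
\]
Finally, $\Omega_n$ is $\Omega_n'$ minus the middle cross-section of the bridge. The sets in Theorem \ref{thm:high} are obtained by dividing lengths by $\Lambda$. Note that $N=cL^{2-d}\Lambda^{d-2}$.

Let $\nu$ be the measure with linear density $CR_k^{d-3}$ on the edges of level $k$. For a suitable $C$, its potential $U^\nu=|x|^{2-d}*\nu$ is at least $1$ on the doubled tubes. The function
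\[
U=\min\Big(1,\ U^\nu+\sum_i|x-x_i|^{2-d}\Big)
\]
is continuous and superharmonic, and it equals $1$ on $\overline\cR$. Since $d\ge4$, an edge of level $k$ has mass at most $C\tau L4^{-k}K^{k(d-2)}\le C\tau L2^{-k}N_k$. So the edges of level $k$ above a selected cube of level $j\ge k$ have total mass at most $C\tau L2^{-k}N_j$. Summing over the levels, we get the following facts.
\begin{enumerate}
\item[(a)] For every $x$, the sum of $|x-x_i|^{2-d}$ over all but a nearest $x_i$ is at most $CL^{2-d}$.
\item[(b)] We have $\|\nabla\min(U^\nu,1)\|^2\le C\nu(\R^d)\le C\tau LN$. In $B(x_i,L/4)$ we have $U^\nu\le C\tau L+C(\tau/r)^{d-3}$, where $r$ is the distance to the edge ending at $x_i$.
\item[(c)] We have $U\le CL^{2-d}$ outside $\frac13D_n$. After rescaling, every $L^1$ limit of $U$ is at most $CL^{2-d}$.
\end{enumerate}
For the last claim, the limit of the rescaled masses is at most $CL^{2-d}$ times surface measure on the two cubes. By (c), Lemma \ref{lem:div} applies to $U$ in $D_n$ for any given $t$, once $L$ is large.

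\subsection{Proof of Theorem \ref{thm:high}}
Fix a solenoidal $u_*\in C_c^\infty(D)$ equal to $e_1$ on $\frac12D$. Let $\hat u=u_*(\cdot/\Lambda)$ and $f=-\Delta\hat u$. Let $u^0$, $u$ and $u'$ be the Stokes solutions in $\Omega_n^0$, $\Omega_n$ and $\Omega_n'$, and let $p^0$ be a pressure for $u^0$.

\emph{Step 1: The flow with sealed orifices.} Let $(Z,\Pi)$ be the decaying solution of
\[
-\Delta Z+\nabla\Pi=-c_0e_1\cH^{d-1}|_{\partial B(0,1)},\qquad\dv Z=0\quad\text{in }\R^d .
\]
This is Stokes' solution for a sphere. For a suitable $c_0>0$, it has $Z=-e_1$ and $\Pi=0$ in the unit ball. It satisfies $|\nabla Z|+|\Pi|\le C(1+|x|)^{1-d}$. The field $Y=\hat u+\sum Z(\cdot-x_i)$ solves the Stokes equations in $\Omega_n^0$, so $u^0$ is its projection onto $V(\Omega_n^0)$.

Choose a solenoidal $Z_\eps\in C_c^\infty(\R^d)$, equal to $-e_1$ near the closed unit ball, with $\|\nabla(Z_\eps-Z)\|\le\eps$. Let $y=\hat u+\sum Z_\eps(\cdot-x_i)$. For large $L$, by (a),
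\[
\|\nabla(y-Y)\|^2\le\eps^2N+C(\eps)\sum_{i\ne j}|x_i-x_j|^{2-d}\le2\eps^2N .
\]
There is also $t=t(\eps)$ such that $\sum|x-x_i|^{2-d}<1-3t$ on the support of $y$. Let $\eta=1-\theta_{t,2t}(U^\nu)$. Lemma \ref{lem:div} gives $z\in H^1_0(\Omega_n^0)$ with $\dv z=y\cdot\nabla\eta$. Then $\eta y-z\in V(\Omega_n^0)$. By (b), $\|\nabla(\eta y-z-y)\|^2\le\eps^2N$ if $\tau$ is small. Hence
\begin{equation}\label{eq:u0}
\|\nabla(u^0-Y)\|^2\le C\eps^2N .
\end{equation}

By Lemma \ref{lem:div} with $t=\frac12$, after adding a constant to $p^0$, the squared $L^2$ norm of $p^0-\sum\Pi(\cdot-x_i)$ on $\frac12D_n\cap\{U<\frac12\}$ is also at most $C\eps^2N$. This set contains the balls $B_i=B(x_i+4s_ie_1,\frac12)$. The pair
\[
\big(u^0-e_1-Z(\cdot-x_i),\ p^0-\Pi(\cdot-x_i)\big)
\]
solves the homogeneous Stokes system in $\{1<|x-x_i|<5,\ s_i(x-x_i)\cdot e_1>\frac12\}$, and its velocity vanishes on the unit sphere. We apply boundary regularity \cite{Ga} there, using (a) for the terms $j\ne i$. Let $\mathbf n$ be the normal pointing out of the ball. We find that the traction $t_i=\partial_{\mathbf n}u^0-p^0\mathbf n$ satisfies
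\[
|t_i-c_0s_i\mathbf n|\le\eps_i\quad\text{on }O_i,\qquad\sum\eps_i^2\le C\eps^2N,
\]
provided $\rho\le\eps$.

\emph{Step 2: Opening the orifices.} Let $v\in V(\Omega_n')$ and $q_i=\int_{O_i}v\cdot\mathbf n$. Since $v$ vanishes on the sphere around $O_i$,
\[
\int_{O_i}|v|\le C\rho^{d/2}\|\nabla v\|_{L^2(B(x_i+s_ie_1,2\rho))}.
\]
Integration by parts in $\Omega_n^0$ therefore gives
\begin{equation}\label{eq:res}
\la f,v\ra-\int\nabla u^0:\nabla v=\sum_i\int_{O_i}t_i\cdot v=c_0\sum_is_iq_i+O\big(\eps(N\rho^d)^{1/2}\|\nabla v\|\big).
\end{equation}
If $v\in V(\Omega_n)$, the fluxes of each tree sum to zero. Thus $\|\nabla(u-u^0)\|\le C\eps(N\rho^d)^{1/2}$.

In $\Omega_n'$ we construct a solenoidal $v$ with $q_i=s_i$. Carrying unit flux between $B_i$ and the interior of $B(x_i,1)$, through $O_i$, costs energy $C\rho^{-d}$. The resulting sources and sinks in the balls $B_i$ are joined by Lemma \ref{lem:div} at cost $CN$. Inside $\cR$ we route the flux along the edges. An edge of level $k$ carries a flux $q\le N_k\le K^{k(d-1)}$, at cost $Cq^2LK^kR_k^{-d-1}$. The fluxes on each level sum to at most $2N$. So level $k$ costs at most
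\[
CNL\tau^{-d-1}(4^{d+1}/K)^k=CNL\tau^{-d-1}4^{-k}.
\]
For small $\rho$ we get $\|\nabla v\|^2\le CN\rho^{-d}$. Now \eqref{eq:res} yields $\|\nabla(u'-u^0)\|\ge(c-C\eps)(N\rho^d)^{1/2}$. With $\eps$ fixed small enough,
\begin{equation}\label{eq:gain}
\la f,u'-u\ra=\|\nabla(u'-u)\|^2\ge cN\rho^d=c\rho^dL^{2-d}\Lambda^{d-2}.
\end{equation}

\emph{Step 3: The limits.} Rescale to $D$, and pass to a subsequence along which both Stokes energies $\Gamma$-converge, to $\cF\ge\cF'$. By \eqref{eq:gain}, $\cF\ne\cF'$.

Let $\varphi\in V(D)$ and $h_n=\theta_{1/4,1/2}(U)$. By \eqref{eq:hardy}, $\|\nabla(h_n\varphi)\|\le C\|\nabla\varphi\|$, and by (c), $h_n\varphi\wto0$. Lemma \ref{lem:div} gives $z_n\wto0$ with $\dv z_n=\varphi\cdot\nabla h_n$. The fields $(1-h_n)\varphi+z_n\in V(\Omega_n^0)$ show that $\cF(\varphi)\le C\|\nabla\varphi\|^2$. So $\cF$ and $\cF'$ are continuous and coercive on $V(D)$.

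Let $V_n\subset V(\Omega_n')$ be the subspace of fields with zero flux through the bridge. It has codimension one and contains $V(\Omega_n)$. Cut the middle third of the bridge into cylinders whose length equals their radius. Their number tends to infinity. Given $v\in V_n$, choose on each side of the valve the cylinder in which $v$ has least energy. Since the flux is zero, a cut-off and Bogovski\u\i's theorem in these two cylinders replace $v$ by a solenoidal field that vanishes between them. This changes $v$ on a set of vanishing volume, and multiplies its energy by at most $1+o(1)$. Hence the energies on $V_n$ also $\Gamma$-converge to $\cF$.

The solution operators for $V_n$ and $V(\Omega_n')$ differ by an operator of rank one. So their limits differ by rank at most one, and so do the inverses of the limits. Thus $\cF-\cF'=l^2$ for a nonzero continuous linear functional $l$.

\emph{Step 4: Nonlocality.} If both forms were local, then $l(\varphi)l(\varphi')=0$ whenever $\varphi$ and $\varphi'$ have disjoint supports. Solenoidal test fields are dense in $V(D)$ for the ball $D$. Each is the divergence of a compactly supported antisymmetric matrix field, and hence a finite sum of solenoidal fields with arbitrarily small supports. So $l$ is nonzero on a sequence of fields whose supports shrink to a point. Then $l$ vanishes on all fields supported away from that point. These are dense in $V(D)$, so $l=0$, a contradiction. \qed

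\appendix
\section{Some useful lemmas}

\subsection{Hardy's inequality}
Let $W\in H^1_{\rm loc}(\Omega)$ be positive, with $-\Delta W\ge a$ for a constant $a\ge0$. The ground state substitution $\varphi=\sqrt W\psi$ gives
\begin{equation}\label{eq:hardy}
\int_\Omega\Big(\frac{|\nabla W|^2}{4W^2}+\frac a{2W}\Big)\varphi^2\le\int_\Omega|\nabla\varphi|^2,\qquad\varphi\in H^1_0(\Omega).
\end{equation}

\subsection{Supersolutions}
Let $B$ have radius $r$, and let $0<a<b$. If $0\le U\le1$ and $(1-r^2\Delta)U\ge0$ in $bB$, then
\begin{equation}\label{eq:harnack}
\fint_{aB}\big(U+r^2|\nabla U|^2\big)\le C(a,b)\inf_{aB}U .
\end{equation}
For the first term this is the weak Harnack inequality. For the second, we test with $\chi^2(1-U)$, where $\chi$ is a cut-off function, and get $\int\chi^2|\nabla U|^2\le\int(|\Delta\chi^2|+r^{-2}\chi^2)U$.

\subsection{Carleson families}
A family $\cS$ of dyadic cubes is \emph{Carleson} if $\sum_{Q\in\cS,\,Q\subset Q_0}|Q|\le C|Q_0|$ for every dyadic $Q_0$. In that case
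\begin{equation}\label{eq:carl}
\begin{gathered}
\sum_{\cS}|Q|\inf_Q|g|\le C\int|g|,\qquad\sum_{\cS}|Q|\Big(\fint_{3Q}|g|^{4/3}\Big)^{3/2}\le C\|g\|^2,\\
\Big\|\sum_{\cS}c_Q\one_Q\Big\|^2\le C\sum_{\cS}c_Q^2|Q| .
\end{gathered}
\end{equation}
The first bound follows by integrating over the level sets of $|g|$. The second follows from the first and the maximal theorem, and the third from the second by duality.

\end{document}
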